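\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}
\newcommand{\n}{\mathbf n}\newcommand{\one}{\mathbf 1}
\newcommand{\cJ}{\mathcal J}\newcommand{\cL}{\mathcal L}\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sur}{Sur}\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title[Double series with three automorphic coefficients]
{Functional equations for double series of Euler type with three automorphic coefficients}
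\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study double series of Euler type with coefficients
$\lambda_1(m)\lambda_2(n)\lambda_3(m+n)$, where $\lambda_i$ comes from a cusp form on
$PGL(d_i)$. The series is smoothed in the ratio $m/n$, and its coefficients are corrected
explicitly when $\gcd(m,n)$ is not squarefree. If $1/d_1+1/d_2+1/d_3>1$, in particular in
degrees $(2,3,3)$, $(2,3,4)$ and $(2,3,5)$, we prove meromorphic continuation to the whole
space and an exact functional equation. The proof identifies the series with a subregular
Fourier coefficient of an Eisenstein series of type $D_n$, $E_6$, $E_7$ or $E_8$. As an
application we obtain triple correlation sums which decay faster than any power of their length.
\end{abstract}
\maketitle

\section{\bf Introduction}

The Euler double zeta-function, and the Dirichlet series which occur in Manin's iterated Mellin
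transforms of two cusp forms \cite{Man}, are special cases of
\begin{equation}\label{general}
\sum_{m,n\geq1}\frac{a_1(m)\,a_2(n)\,a_3(m+n)}{m^{s_1}n^{s_2}(m+n)^{s_3}} .
\end{equation}
A single Dirichlet series with automorphic coefficients has a meromorphic continuation and a
functional equation. One would like to know which double series share these properties.

When $a_3=1$, the Mellin--Barnes formula separates $m$ from $n$, and the continuation follows
from that of single series (Matsumoto and Tanigawa \cite{MT}). Matsumoto \cite{Mat04} found a
functional equation for the Euler double zeta-function whose dual side is a series of confluent
hypergeometric functions. It becomes symmetric on certain hyperplanes \cite{KMT}. Choie and
Matsumoto \cite{CM} extended it to an arbitrary sequence $a_2$, and proved a second equation when
$a_2$ comes from a cusp form. For versions in higher depth see Toma \cite{To} and Yokoi \cite{Yo}.

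A non-periodic coefficient on $m+n$ makes the problem much harder (see \cite[\S3]{Mat21}),
because the series is then built from shifted convolution sums. For three holomorphic cusp forms,
Hulse, Kuan, Lowry-Duda and Walker \cite{HKLW} continued a series of this kind to $\C^2$ by the
spectral theory of $GL(2)$. That method needs two sequences of degree two. In higher degree there
are estimates and asymptotic formulas, for example \cite{Mun,BL,HS,Wa}. But when all three
sequences are cuspidal and two have degree at least three, we know of no earlier continuation to
the whole plane and no functional equation.

In this paper we prove both, for cusp forms whose degrees $d_1,d_2,d_3\ge2$ satisfy
\begin{equation}\label{dynkin}
\frac1{d_1}+\frac1{d_2}+\frac1{d_3}>1 .
\end{equation}
Up to order, the solutions are $(2,2,d)$, $(2,3,3)$, $(2,3,4)$ and $(2,3,5)$. They correspond to
the Dynkin diagrams $D_{d+2}$, $E_6$, $E_7$ and $E_8$, and the double series turns out to be a
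Fourier coefficient of an Eisenstein series on the group of that type.

We make two changes to \eqref{general}. First, we insert a smooth cutoff in $m/n$. Without it,
the limit $\Re s_2\to\infty$ would be a convolution series with fixed shift, about which we prove
nothing. Secondly, we modify the coefficient when $\gcd(m,n)$ has a square factor. In degrees
$(2,2,2)$ this only multiplies the series by the usual zeta factor of the Rankin--Selberg method.
In general it amounts to letting $m,n$ run over all finitely generated abelian groups of rank
one, and not over $\Z$ alone.

Our Eisenstein series are those of the Langlands--Shahidi method \cite{La,Sh}, used by Kim and
Shahidi \cite{KS} for triple product $L$-functions. In place of their Whittaker coefficient we
compute the coefficient attached to the subregular nilpotent orbit. The ideas of correcting a
multiple series so that local functional equations hold, and of finding it inside an Eisenstein
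series, come from the theory of Weyl group multiple Dirichlet series \cite{CG,BBF}. There the
variables are coupled by residue symbols rather than by addition. Our formula for the correction
is modelled on Hua's count of quiver representations \cite{Hua} and on reflection functors.

\section{\bf Statement of results}

Fix $d_1,d_2,d_3\geq2$ satisfying \eqref{dynkin}. Let $\pi_i$ be a cuspidal automorphic
representation of $PGL(d_i)$ over $\Q$, and put $\pi=\pi_1\otimes\pi_2\otimes\pi_3$. Let $N$ be
any positive integer divisible by the primes at which $\pi$ ramifies. Write
\[
L(s,\pi_i)=\sum_{n\ge1}\lambda_i(n)n^{-s}=\prod_p\prod_{j=1}^{d_i}(1-t_{ij}(p)p^{-s})^{-1}.
\]
For an abelian group $A$ of order $p^{\ell(A)}$ and $t=(t_1,\dots,t_d)$, put
\[
\tau_t(A)=\sum_{A=A_0\supset A_1\supset\dots\supset A_d=0}\ \prod_{j=1}^d t_j^{\ell(A_{j-1}/A_j)} .
\]
This is symmetric in $t$, since a finite abelian group has as many subgroups of order $k$ as of
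index $k$. For any finite abelian group $A=\bigoplus_pA_p$ put
$\lambda_i(A)=\prod_p\tau_{t_i(p)}(A_p)$. Thus $\lambda_i(\Z/n\Z)=\lambda_i(|n|)$.

For a column vector $\n=(n_1,n_2)$ we always write $n_3=-n_1-n_2$, and we call $\n$ \emph{regular}
if $n_1n_2n_3\neq0$. For regular $\n\in\Z^2$ and a finite abelian group $T$, let
\[
\mu_T(\n)=\frac1{|T|^2}\sum_{\substack{a_1,a_2,a_3\in T\\a_1+a_2+a_3=0}}\
\prod_{i=1}^3\lambda_i\bigl((\Z\oplus T)/\Z(n_i,a_i)\bigr).
\]
Define $H$ by the following identity of formal Dirichlet series, for primitive regular $\n$:
\begin{equation}\label{H-def}
\sum_{k\geq1}\frac{H(k\n)}{k^s}
=\Bigl(\sum_T\frac{\lambda_1(T)\lambda_2(T)\lambda_3(T)}{|\Aut T|\,|T|^{s-1}}\Bigr)^{-1}
\sum_{k,\,T}\frac{\mu_T(k\n)}{|\Aut T|\,|T|^{s-1}k^s}.
\end{equation}
On the right, $T$ runs over isomorphism classes, and $k\ge1$ and $|T|$ are prime to $N$. All the
sums factor over primes, so $H=\prod_pH_p$. We have $H(m,n)=0$ if $\gcd(m,n,N)>1$. In Section
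\ref{sec-3} we shall see that, for $m,n\ge1$,
\begin{equation}\label{sqfree}
H(m,n)=\lambda_1(m)\lambda_2(n)\lambda_3(m+n)
\end{equation}
whenever $\gcd(m,n)$ is squarefree and prime to $N$.

\begin{thm}\label{thm-1}
{\rm(Meromorphic continuation)} For $\varphi\in C_c^\infty(0,\infty)$, the series
\[
L(s_1,s_2,s_3;\varphi)=\sum_{m,n\geq1}\frac{H(m,n)\,\varphi(m/n)}{m^{s_1}n^{s_2}(m+n)^{s_3}}
\]
converges absolutely when $\Re(s_1+s_2+s_3)$ is large, and continues meromorphically to $\C^3$.
Its singularities lie on hyperplanes on which $s_1+s_2+s_3$ is constant.
\end{thm}

The functional equation sends $s=s_1+s_2+s_3$ to $2-s$. As in \cite{CM}, it involves special
functions defined by integrals, which we now introduce.

Let $G$ be the adjoint Chevalley group whose Dynkin diagram has a central root $\alpha_0$ and
three arms $\alpha_{i1},\dots,\alpha_{i,d_i-1}$, with $\alpha_{i1}$ adjacent to $\alpha_0$. Let
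$M$ be the Levi subgroup with simple roots $\alpha_{ij}$. Its quotient by its centre is
$\prod_iPGL(d_i)$, with $\alpha_{ij}$ in position $(j,j+1)$, and we regard $\pi$ as a
representation of $M(\A)$. We use the following unipotent groups, generated by positive roots:
\begin{itemize}
\item $U$, by all positive roots except $\alpha_0$;
\item $R$, by the positive roots outside $M$;
\item $U_M=U\cap M$ and $R'=U\cap R$, so that $U=U_M\ltimes R'$.
\end{itemize}
We write $\beta\in U$ or $\beta\in R$ for the roots of these groups. Let $P=M\bar R$ be the
parabolic subgroup opposite to $MR$, and let $\iota:SL_2\to G$ be attached to $\alpha_0$.

Let $u_\beta$ be the coordinates of $u\in U$, and put
$v_i(u)=(u_{\alpha_0+\alpha_{i1}},u_{\alpha_{i1}})$. We choose signs so that
$v_i(\iota(g)u\iota(g)^{-1})=gv_i(u)$. With $\kappa_i(\n)=n_i$, and $e$ the standard character of
$\A/\Q$, define characters of $U$ by
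\[
\psi(u)=e\Bigl(\sum_i\kappa_i(v_i(u))+\sum_i\sum_{j\geq2}u_{\alpha_{ij}}\Bigr),\qquad
\psi_g(u)=\psi(\iota(g)^{-1}u\iota(g)).
\]

Put $D=\sum_i(d_i-1)$, and let $\nu$ be the positive character of $M$ with
$\nu(\alpha_0^\vee(c))=|c|^{-1}$. The modulus character of $P$ is $\nu^{D+2}$. Let $S$ consist of
$\infty$ and the primes dividing $N$. Let $I(s,\pi)$ be the space of smooth functions
$f_s:G(\Q_S)\to\pi_S$ with
\[
f_s(\bar rmh)=\nu(m)^{s+D/2}\pi(m)f_s(h)\qquad(\bar r\in\bar R,\ m\in M).
\]
The unitary axis is $\Re s=1$. We identify these spaces for different $s$ by restricting to the
standard maximal compact subgroup $K$, and write $f$ for the restriction. Factor the global
Whittaker functional of $\pi$ as $\cW=\prod_v\cW_v$, with $\cW_p=1$ on the spherical vector for
$p\nmid N$. For regular $\n$, choose $g\in SL_2$ with $g\n=(0,1)$. Put
$a_\n=(\operatorname{diag}(n_i,1,\dots,1))_{i}\in\prod_iPGL(d_i)$ and
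\begin{equation}\label{J-def}
\cJ(f,\n;s)=\prod_i|n_i|^{(1-d_i)/2}\int_{R'}\cW\bigl(\pi(a_\n)f_s(u\iota(g))\bigr)\,
\psi_g(u)^{-1}du .
\end{equation}
Everything here is taken over $\Q_S$. The same integral at one place $v$ is denoted by $\cJ_v$.
It converges for large $\Re s$, is independent of $g$, and is homogeneous of degree $-s$ in $\n$
(Lemma \ref{lem-hom}). Define
\begin{equation}\label{Z-def}
Z(s,f;\pi)=\sum_{\n}\cJ(f,\n;s)\prod_{p\nmid N}H_p(\n),
\end{equation}
where $\n$ runs over the regular vectors of $\Z^2$, up to sign, with $\gcd(n_1,n_2,N)=1$. Every
series $L(s_1,s_2,s_3;\varphi)$ is of this form (Lemma \ref{lem-weight}).

Let $\pi'=\tilde\pi_1\otimes\tilde\pi_2\otimes\tilde\pi_3$ be the contragredient, with the two
factors of equal degree interchanged if $G$ has type $E_6$, or type $D_n$ with $n$ odd. Let
$\cF(s):I(s,\pi)\to I(2-s,\pi')$ be the standard intertwining operator multiplied by Shahidi's
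local coefficient \cite{Sh}. That is, it is normalized to preserve the entire, non-zero functional
\[
\cW^G(f_s)=\int_{R(\Q_S)}\cW(f_s(u))\,e(-u_{\alpha_0})\,du .
\]
It depends only on the local data at $S$, and acts on each $K$-type by a finite matrix of
meromorphic functions.

\begin{thm}\label{thm-2}
{\rm(The functional equation)} The series \eqref{Z-def} converges absolutely for large $\Re s$,
continues meromorphically to $\C$, and satisfies
\[
Z(s,f;\pi)=Z(2-s,\cF(s)f;\pi').
\]
\end{thm}

For even Maass forms of level one the equation is a scalar one. Suppose that $N=1$ and that
$\pi_{i,\infty}$ is induced from the character $\prod_j|a_j|^{-\theta_{ij}}$ of the diagonal torus.
Define $z_\beta$, linear in $\beta$, by
\[
z_{\alpha_0}=s-1-\theta_{11}-\theta_{21}-\theta_{31},\qquad
z_{\alpha_{ij}}=\theta_{ij}-\theta_{i,j+1},
\]
and let $\Gamma_\R$ be the gamma factor of the Riemann zeta-function. Let $f^\circ$ be the
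$K$-fixed vector, normalized so that the Whittaker function of $f^\circ(1)$ is Jacquet's integral
times $\prod_{\beta\in U_M}\Gamma_\R(1+z_\beta)$. For $h\in G(\R)$, acting by right translation,
put
\[
\Psi_h(\n;s)=\prod_{\beta\in R}\Gamma_\R(1+z_\beta)\cdot\cJ(hf_s^\circ,\n;s).
\]

\begin{thm}\label{thm-3}
{\rm(The symmetric form)} In this situation, the function
\[
\xi_h(s;\pi)=\sum_{\substack{m,n\in\Z\\ mn(m+n)\neq0}}H(m,n)\,\Psi_h(m,n;s)
\]
continues meromorphically to $\C$, and $\xi_h(s;\pi)=\xi_h(2-s;\pi')$.
\end{thm}

\begin{rmk}
For generic $s$ the representation $I(s,\pi)$ is irreducible, so the translates $hf_s^\circ$ span
a dense subspace. By Lemma \ref{lem-weight}, the functions $\Psi_h$ therefore do not all vanish.
\end{rmk}

The functional equation gives the following application. The sum in it has about $X^2$ terms.

\begin{cor}\label{cor}
Let $(d_1,d_2,d_3)=(2,3,d)$ with $d=3,4$ or $5$, let $N=1$, and let $\pi_\infty$ be spherical and
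tempered. Assume that $\pi_3\not\simeq\tilde\pi_2$ if $d=3$, and that
$\pi_2\not\simeq\tilde\pi_2$ if $d=4,5$. Then $L(s_1,s_2,s_3;\varphi)$ is entire. Moreover, for
all $V\in C_c^\infty((0,\infty)^2)$ and $A>0$,
\[
\sum_{m,n\geq1}H(m,n)\,V\Bigl(\frac mX,\frac nX\Bigr)\ll_{\pi,V,A}X^{-A}\qquad(X\geq1).
\]
\end{cor}

Sections \ref{sec-3} to \ref{sec-5} show that $H_p$ is given by the unramified integral
\eqref{J-def}. The global argument occupies Sections \ref{sec-6} and \ref{sec-7}, and the
corollary is proved in Section \ref{sec-8}.

\section{\bf A self-duality of the coefficients}\label{sec-3}

Until the end of Section \ref{sec-5} we fix $p\nmid N$. We write $O=\Z_p$, $v$ for the valuation,
and $\tau_i=\tau_{t_i}$, and we treat the $t_{ij}$ as variables. The first lemma belongs to the
theory of Hall algebras (compare \cite[Chapters II, III]{Mac}). We include a proof.

\begin{lem}\label{lem-hall}
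Put $\omega(t)=\sum_T\tau_t(T)/|\Aut T|$, the sum being over finite $O$-modules. Let $A$ and $T$
be finite $O$-modules.
\begin{enumerate}
\item[(i)] $\sum_{A'}\tau_t(A')\,|\Sur(A',A)|/|\Aut A'|=\omega(t)\tau_t(A)$.
\item[(ii)] The mean of $\tau_t(A')$ over the classes of extensions $0\to T\to A'\to A\to0$ in
$\Ext^1(A,T)$ is $\tau_t(A)\tau_t(T)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $g^{A'}_{A,T}$ count the submodules of $A'$ isomorphic to $T$ with quotient isomorphic to $A$.
We claim that $h(A)=\tau_t(A)/|\Aut A|$ satisfies
\begin{equation}\label{hall}
\sum_{A'}g^{A'}_{A,T}\,h(A')=h(A)h(T).
\end{equation}
Take a flag $F=F_0\supset\dots\supset F_d=0$ with $F_{j-1}/F_j\simeq O^r$. For $F'\subset F$ of
finite index, let $A_j$ be the image of $F_j$ in $F/F'$. Give $F'$ the weight
$\prod_j(t_jp^{-jr})^{\ell(A_{j-1}/A_j)}$, and let $h_r(A)$ be the total weight of the $F'$ with
$F/F'\simeq A$. With its induced flag, $F'$ is isomorphic to $F$, and the weights multiply in
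towers $F''\subset F'\subset F$. Hence $h_r$ satisfies \eqref{hall}. As $r\to\infty$, the number of
surjections $F\to A$ which induce a given chain $(A_j)$ is asymptotic to
\[
\prod_j|A_{j-1}|^r=\prod_jp^{jr\ell(A_{j-1}/A_j)} .
\]
So $h_r\to h$, which proves \eqref{hall}.

Now (i) follows from $|\Sur(A',A)|=|\Aut A|\sum_Tg^{A'}_{A,T}$. By Riedtmann's formula \cite{Ri},
the number of extension classes with middle term $A'$ is
\[
g^{A'}_{A,T}\,|\Hom(A,T)|\,|\Aut A|\,|\Aut T|\,/\,|\Aut A'| .
\]
Since $|\Ext^1(A,T)|=|\Hom(A,T)|$, this gives (ii).
\end{proof}

Let $\mu_T(\n)$ now denote the local factor, defined with $O$ in place of $\Z$. If $\n\in O^2$ is
primitive, two of the $n_i$ are units, and the two corresponding quotients of $O\oplus T$ are
isomorphic to $T$. The third quotient is equidistributed in $\Ext^1(O/n_i,T)=T/n_iT$. By (ii),
\[
\mu_T(\n)=\prod_i\tau_i(T)\,\tau_i(O/n_i).
\]
So the terms with $k=1$ on the right of \eqref{H-def} contribute only to $H_p(\n)$. Hence both
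$H_p(\n)$ and $H_p(p\n)$ are given by the term $T=0$, and \eqref{sqfree} follows.

We next set up the duality. Let $\mathcal S=C_c^\infty(\Q_p^2)$, and for $c\in\mathcal S$ put
\[
(x_0c)(\n)=p\,c(\n/p),\qquad
\hat c(\n)=\int c(\mathbf m)\,e(\det(\mathbf m,\n))\,d\mathbf m .
\]
Then $\widehat{x_0c}=x_0^{-1}\hat c$. Put $x_{ij}=t_{i,j+1}/t_{ij}$. For a family $b=(b_{ij})$ of
non-negative integers write
\[
x^b=\prod x_{ij}^{b_{ij}},\qquad |b|=\sum b_{ij},\qquad B(b)=b_{11}+b_{21}+b_{31}.
\]
The formal series $C=\sum_bx^bc_b$ with $c_b\in\mathcal S$ form a module over
$\C[x_0^{\pm1}][[x_{ij}]]$. Define
\[
C^*=\sum_bx^bx_0^{B(b)}\hat c_b .
\]
This operation is semilinear for the ring automorphism $*$ which sends $x_0$ to $x_0^{-1}$ and
$x_{i1}$ to $x_0x_{i1}$, and fixes the other $x_{ij}$. If $\Lambda\subset O^2$ is a lattice of
index $p^a$, then $\hat\one_\Lambda=x_0^{-a}\one_\Lambda$, and so
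\begin{equation}\label{lattice}
(x^bx_0^k\one_\Lambda)^*=x^bx_0^{B(b)-a-k}\one_\Lambda .
\end{equation}
Call $C$ \emph{admissible} if
\begin{enumerate}
\item[(a)] $c_0=\one_{O^2}$, and every $c_b$ is supported in $O^2$;
\item[(b)] $C^*=C$;
\item[(c)] for each regular $\n\in O^2$, the series $C(\n)\prod_it_{i1}^{v(n_i)}$ is a Laurent
polynomial, symmetric in $t_{i1},\dots,t_{id_i}$ for each $i$.
\end{enumerate}

\begin{prop}\label{prop-H}
There is an admissible $C$ with $H_p(\n)=C(\n)\prod_it_{i1}^{v(n_i)}$ for all regular $\n\in O^2$.
\end{prop}

\begin{proof}
Let $\tau_i'$ be $\tau_t$ for $t=(t_{i2}/t_{i1},\dots,t_{id_i}/t_{i1})$, and let $\omega_i$ be the
corresponding series $\omega(t)$. Then $\tau_i'(A)$ is a polynomial in the $x_{ij}$, homogeneous of
degree $\ell(A)$ in $x_{i1}$, and
\[
\bar\tau_i(A):=t_{i1}^{-\ell(A)}\tau_i(A)=\sum_{A_1\subset A}\tau_i'(A_1).
\]
Define $\bar\mu_T$ like $\mu_T$, with $\bar\tau_i$ in place of $\tau_i$, and extend it by zero
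outside $O^2$. Power series in $x_0$ act on such functions of regular vectors. Definition
\eqref{H-def} says that $H_p(\n)=C(\n)\prod_it_{i1}^{v(n_i)}$, where $C=Z_0^{-1}Z_1$ and
\[
Z_0=\sum_T\frac{x_0^{\ell(T)}}{|\Aut T|}\prod_i\bar\tau_i(T),\qquad
Z_1=\sum_T\frac{x_0^{\ell(T)}}{|\Aut T|}\,\bar\mu_T .
\]
Property (c) is clear from \eqref{H-def}. It remains to show that $C$ has coefficients in
$\mathcal S$ and satisfies (a) and (b).

Sort homomorphisms by their images and use $|\Hom(A,T)|=|\Hom(T,A)|$. With
$\omega_0=\omega(x_0)$, Lemma \ref{lem-hall}(i) gives
\begin{align}
\sum_{A}\frac{\tau_i'(A)}{|\Aut A|}|\Hom(A,T)|&=\omega_i\,\bar\tau_i(T),\label{hom1}\\
\sum_T\frac{x_0^{\ell(T)}}{|\Aut T|}|\Hom(A,T)|&=\omega_0\sum_{A'\subset A}x_0^{\ell(A')}.\label{hom2}
\end{align}
Therefore $\omega_1\omega_2\omega_3Z_0=\omega_0Y_0$, where
\[
Y_0=\sum_{A_1,A_2,A_3}\ \prod_i\frac{\tau_i'(A_i)}{|\Aut A_i|}
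\sum_{A'\subset A_1\oplus A_2\oplus A_3}x_0^{\ell(A')}.
\]
Every monomial $x^b$ in the term $(A_1,A_2,A_3)$ has $B(b)=\ell(A_1\oplus A_2\oplus A_3)$. By the
duality between order and index of subgroups, $Y_0^*=Y_0$.

For $Z_1$ we use pairs $(E,\epsilon)$, where $E$ is a finitely generated $O$-module of rank one and
$\epsilon\in E$ is not torsion. Morphisms of pairs preserve the marked element. The analogue of
\eqref{hom1} is
\begin{equation}\label{hom3}
\sum_{(E',\epsilon')}\frac{\tau_i'(E'/O\epsilon')}{|\Aut(E',\epsilon')|}\,
\bigl|\Hom((E',\epsilon'),(E,\epsilon))\bigr|=\omega_i\,\bar\tau_i(E/O\epsilon).
\end{equation}
To see this, fix the image $E''\ni\epsilon$ and put $A''=E''/O\epsilon$. The groupoid of
surjections of pairs onto $(E'',\epsilon)$ is equivalent to the groupoid of surjections $A'\to A''$
of finite modules, by $A'=E'/O\epsilon'$ and $E'=E''\times_{A''}A'$. So Lemma \ref{lem-hall}(i)
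shows that this image contributes $\omega_i\tau_i'(A'')$.

Apply \eqref{hom3} to the three pairs $(O\oplus T,(n_i,a_i))$ which occur in $\bar\mu_T(\n)$. This
introduces a sum over three pairs $(E_i,\epsilon_i)$. Put
\[
\cE=(E_1\oplus E_2\oplus E_3)/O(\epsilon_1,\epsilon_2,\epsilon_3)\simeq O^2\oplus\cE_{\rm tor}.
\]
After summing over the $a_i$, we are counting the homomorphisms $\cE\to O\oplus T$ whose first
component sends each $\epsilon_i$ to $n_i$. Their number is
\[
\one_{\Lambda(\cE)}(\n)\,|T|^2\,|\Hom(\cE_{\rm tor},T)|,
\]
where $\Lambda(\cE)\subset O^2$ is the image of $\Hom(\cE,O)$ under evaluation at
$(\epsilon_1,\epsilon_2)$. By \eqref{hom2} we obtain $\omega_1\omega_2\omega_3Z_1=\omega_0Y_1$,
where
\[
Y_1=\sum_{(E_i,\epsilon_i)}\ \prod_i\frac{\tau_i'(E_i/O\epsilon_i)}{|\Aut(E_i,\epsilon_i)|}
\sum_{A'\subset\cE_{\rm tor}}x_0^{\ell(A')}\,\one_{\Lambda(\cE)} .
\]
Every monomial $x^b$ in a given term has $B(b)=\sum_i\ell(E_i/O\epsilon_i)$. Hence each
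coefficient of $Y_1$ is a finite sum. The $\epsilon_i$ span a free submodule of $\cE$ of rank two
and colength $B(b)$, so $\Lambda(\cE)$ has index $p^{B(b)-\ell(\cE_{\rm tor})}$. By
\eqref{lattice}, the operation $*$ replaces $\ell(A')$ by $\ell(\cE_{\rm tor}/A')$. Thus
$Y_1^*=Y_1$. The terms of $Y_0$ and $Y_1$ with $b=0$ are $1$ and $\one_{O^2}$. So
$C=Y_0^{-1}Y_1$ satisfies (a) and (b).
\end{proof}

\section{\bf Uniqueness of the coefficients}\label{sec-4}

So far we have not used \eqref{dynkin}. It is what forces the correction to be unique.

\begin{prop}\label{prop-unique}
There is only one admissible series.
\end{prop}

\begin{proof}
Let $\sum_bx^bc_b$ be the difference of two admissible series, and suppose that it is not zero.
Choose $b$ with $c_b\neq0$ and $|b|$ minimal. Then $b\neq0$.

Let $\n$ be regular with $c_b(\n)\neq0$. The exponents of $t_{i1},\dots,t_{id_i}$ in
$x^b\prod_it_{i1}^{v(n_i)}$ are
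\[
v(n_i)-b_{i1},\quad b_{i1}-b_{i2},\quad\dots,\quad b_{i,d_i-1}.
\]
This sequence is non-increasing. Otherwise, by (c), interchanging two adjacent entries would give
a $b'$ with $|b'|<|b|$ and $c_{b'}(\n)\neq0$. In particular all entries are non-negative, so
$b_{i1}\geq b_{ij}$ for all $j$, and $B(b)>0$. Also the first entry is at least the mean
$v(n_i)/d_i$. Hence
\[
v(n_i)\geq k_i:=\bigl\lceil b_{i1}/(1-1/d_i)\bigr\rceil .
\]
Since regular vectors are dense, $c_b$ is supported in the lattice
$\Lambda=\{\n:v(n_i)\geq k_i\text{ for all }i\}$.

Renumber so that $k_1\geq k_2\geq k_3$. Then $k_1>0$, and $\Lambda$ has index $p^{k_1+k_2}$. By
(b), the function $c_b=x_0^{B(b)}\hat c_b$ is periodic with respect to $p^{B(b)-k_1-k_2}\Lambda$.
As it is non-zero and supported in $\Lambda$, we must have $B(b)\geq k_1+k_2$. But \eqref{dynkin}
gives
\[
B(b)\leq(k_1-k_2)\Bigl(1-\frac1{d_1}\Bigr)+k_2\sum_i\Bigl(1-\frac1{d_i}\Bigr)<k_1+k_2,
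\]
a contradiction.
\end{proof}

\begin{rmk}
In degrees $(2,2,2)$, let $\Lambda_b=\{\n:v(n_i)\geq b_{i1}\text{ for all }i\}$. The series with
$c_b=\sum_{0\leq k\leq\min_ib_{i1}}x_0^k\one_{\Lambda_b}$ is admissible. So for $N=1$ we have
$H(\n)=\sum_{k^2\mid\n}k\prod_i\lambda_i(|n_i|/k^2)$, and the correction is the factor
$\zeta(2s-1)$.
\end{rmk}

\section{\bf A $p$-adic integral expression}\label{sec-5}

We begin with the formal properties of \eqref{J-def}, which hold at every place.

\begin{lem}\label{lem-hom}
The integral $\cJ_v(f,\n;s)$ converges for large $\Re s$, does not depend on $g$, and satisfies
$\cJ_v(f,c\n;s)=|c|^{-s}\cJ_v(f,\n;s)$.
\end{lem}

\begin{proof}
Whittaker functions of cusp forms are bounded, so the integral is dominated by a standard
intertwining integral. The functional $\cW\circ\pi(a_\n)$ transforms under $U_M$ by $\psi_g$.
Hence we may view the integral as one over $U_M\backslash U$. Two choices of $g$ differ on the left
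by a lower unipotent matrix. Its image under $\iota$ lies in $\bar R$, normalizes $U$ and
centralizes $U_M$, so the integral is unchanged.

Replacing $\n$ by $c\n$ replaces $\iota(g)$ by $\alpha_0^\vee(c)\iota(g)$. Conjugation by
$\alpha_0^\vee(c)$ multiplies $du$ by $|c|^D$, and
$\pi(a_{c\n})\pi(\alpha_0^\vee(c))=\pi(a_\n)$. The total factor is therefore
$|c|^{-D/2}\,|c|^{D}\,|c|^{-s-D/2}=|c|^{-s}$.
\end{proof}

For $\gamma=k\alpha_0+\sum b_{ij}\alpha_{ij}$ write $x^\gamma=x_0^kx^b$. On these monomials $*$
acts as the reflection in $\alpha_0$. Put
\[
\cL_p(s)=\prod_{\beta\in R}(1-p^{-1}x^\beta)^{-1}\qquad\text{with}\quad
x_0=p^{1-s}t_{11}t_{21}t_{31}.
\]

\begin{prop}\label{prop-local}
For the spherical vector $f_p^\circ$ and primitive regular $\n\in O^2$,
\[
\cL_p(s)\,\cJ_p(f_p^\circ,\n;s)=\sum_{k\geq0}H_p(p^k\n)\,p^{-ks}.
\]
\end{prop}

\begin{proof}
We shall build an admissible series from the integral. Let $\chi$ be an unramified character of
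the maximal torus, and put $x^\beta=\chi(\beta^\vee(p^{-1}))$. Assume that $|x_0|<1$ and
$|x_{ij}|<1$. Let $\phi$ be the spherical vector, with $\phi(1)=1$, in the normalized induction of
$\chi$ from the negative Borel subgroup. Put
\[
J(\n)=\int_U\phi(\iota(g)u)\,\psi(u)^{-1}du=\int_U\phi(u\iota(g))\,\psi_g(u)^{-1}du .
\]
Write $y=x_0/p$ and $c^\sharp(\n)=\sum_{k\in\Z}c(p^k\n)y^k$. Then $(x_0c)^\sharp=x_0c^\sharp$.

\emph{Step 1: properties {\rm(a)} and {\rm(b)}.} For $u\in U$ we have
$\phi(u)=y^{k}p^{-|b|}x^{b}$, with integer exponents $k=k(u)$ and $b=b(u)$ independent of $\chi$.
The Gindikin--Karpelevich formula \cite{La} states that
\[
\int_U\phi(u)\,du=\prod_{\beta\in U}\frac{1-p^{-1}x^\beta}{1-x^\beta}.
\]
Every $\beta\in U$ involves some $\alpha_{ij}$. Comparing coefficients, we find that the exponents
are non-negative, that each set $U_b=\{u:b(u)=b\}$ has finite volume, and that $U_0=U(O)$.

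By the Iwasawa decomposition in the simply connected cover of $G$, we may write
\[
u\in\bar u\,\iota(g')\,a\,G(O),\qquad a=\prod\alpha_{ij}^\vee(p^{-b_{ij}}),
\]
with $b=b(u)$, $g'\in SL_2(\Q_p)$, and $\bar u$ in the group opposite to $U$. Put
$\Delta=\operatorname{diag}(p^{B(b)},1)$. Since $\alpha_0(a)=p^{B(b)}$, we have
\[
\phi(\iota(g)u)=p^{-|b|}x^b\,\phi\bigl(\iota(\Delta^{-1}gg'\Delta)\bigr).
\]
On $SL_2$ we have $\phi(\iota(g))=(1-y)\one_{O^2}^\sharp(\n)$ when $g\n=(0,1)$. Hence
\[
\phi(\iota(g)u)=(1-y)\,p^{-|b|}x^b\,\one_{\Lambda(u)}^\sharp(\n),\qquad
\Lambda(u)=g'\Delta O^2 .
\]
For $g\in SL_2(O)$ the left side equals $\phi(\iota(g)u\iota(g)^{-1})$, in which the exponent of
$y$ is non-negative. So $\Lambda(u)\subset O^2$, and its index is $p^{B(b)}$. There are finitely
many such lattices for each $b$. Thus
\[
C'=\prod_{\beta\in U}(1-p^{-1}x^\beta)^{-1}\sum_bp^{-|b|}x^b
\int_{U_b}\psi(u)^{-1}\one_{\Lambda(u)}\,du
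\]
is a series with coefficients in $\mathcal S$ which satisfies (a), and
\begin{equation}\label{Csharp}
(C')^\sharp(\n)=J(\n)\prod_{\beta>0}(1-p^{-1}x^\beta)^{-1}.
\end{equation}
Each $x^b\one_{\Lambda(u)}$ is fixed by $*$, by \eqref{lattice}, and the reflection in $\alpha_0$
permutes the roots of $U$. Hence $C'$ satisfies (b).

\emph{Step 2: property {\rm(c)}.} Let $\prod_jt_{ij}=1$ for each $i$. Take for $\chi$ the product
of $\nu^{s-1}$ and the character $\prod t_{ij}^{v(a_{ij})}$ of the diagonal torus of
$\prod_iPGL(d_i)$. Then $x_{ij}=t_{i,j+1}/t_{ij}$ and $x_0=p^{1-s}t_{11}t_{21}t_{31}$, as before.

Let $W_t$ be the spherical Whittaker function on $\prod_iPGL(d_i,\Q_p)$ with $W_t(1)=1$. By
Casselman and Shalika \cite{CS}, each value of $W_t$ is a symmetric Laurent polynomial in $t$, and
Jacquet's integral over $U_M$ equals $W_t\prod_{\beta\in U_M}(1-p^{-1}x^\beta)$. We use $W_t$ to
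define $\cJ_p(f_p^\circ,\n;s)$ for arbitrary $t$. In $J(\n)$, integrate first over $U_M$,
conjugating the variable by $a_\n$. This change of variable produces the factor
$\prod_i|n_i|^{(1-d_i)/2}t_{i1}^{-v(n_i)}$. So for primitive regular $\n$, formula \eqref{Csharp}
becomes
\begin{equation}\label{compare}
\sum_{k\geq0}p^{-ks}\,C'(p^k\n)\prod_it_{i1}^{v(n_i)+k}=\cL_p(s)\,\cJ_p(f_p^\circ,\n;s).
\end{equation}

Take $g\in SL_2(O)$. The coefficient of $p^{-ks}$ in $\cJ_p$ is the integral over
$\{u\in R':k(u)=k\}$ of a right $R'(O)$-invariant function. This set is compact. Indeed, let $w$
span the top exterior power of the Lie algebra of $\bar R$. Then $p^{k(u)}$ is a positive power of
$\|u^{-1}w\|$, and $u\mapsto u^{-1}w$ is a closed embedding of $R$. So the coefficient is a finite
linear combination of values of $W_t$. The coefficients of $\cL_p(s)$ are also symmetric Laurent
polynomials, because the Weyl group of $M$ permutes the roots of $R$.

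Thus \eqref{compare} proves (c) under the restriction $\prod_jt_{ij}=1$. The restriction is
harmless, since the series in (c) is homogeneous in each group of variables. So $C'$ is admissible,
and the result follows from \eqref{compare} and Propositions \ref{prop-H} and \ref{prop-unique}.
\end{proof}

\section{\bf Unfolding the Eisenstein series}\label{sec-6}

Extend $f_s\in I(s,\pi)$ to $G(\A)$ by the spherical vectors outside $S$. Each $f_s(h)$ is then a
cusp form on $M(\A)$, and we write $f_s[h]$ for its value at the identity. Put
\begin{gather*}
E(h,s,f)=\sum_{\gamma\in P(\Q)\backslash G(\Q)}f_s[\gamma h],\qquad
\cL(s,\pi)=\prod_{p\nmid N}\cL_p(s),\\
E_\psi(s,f)=\int_{U(\Q)\backslash U(\A)}E(u,s,f)\,\psi(u)^{-1}du .
\end{gather*}
The function $\cL$ is a product of partial Langlands--Shahidi $L$-functions.

\begin{prop}\label{prop-global}
For large $\Re s$, the series \eqref{Z-def} converges absolutely, and
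\[
Z(s,f;\pi)=\cL(s,\pi)\,E_\psi(s,f).
\]
\end{prop}

\begin{proof}
Cusp forms are bounded, so everything below is dominated by a convergent Eisenstein series with
positive terms.

By the Bruhat decomposition, each double coset in $P(\Q)\backslash G(\Q)/U(\Q)$ contains an element
$w\iota(g)$, with $w$ in the Weyl group and $g\in SL_2(\Q)$. Its contribution to $E_\psi$ is
\begin{equation}\label{cell}
\int_{(U\cap w^{-1}Pw)(\Q)\backslash U(\A)}f_s[wu\iota(g)]\,\psi_g(u)^{-1}du .
\end{equation}
Let $\varpi$ be the fundamental coweight of $\alpha_0$, and put $\eta=w^{-1}\varpi$. By moving the
reflection in $\alpha_0$ from $w$ to $g$, we may assume that $\langle\alpha_0,\eta\rangle\geq0$.

Suppose that \eqref{cell} is not zero. Since $f_s$ is left $\bar R(\A)$-invariant, we must have
$\langle\beta,\eta\rangle\geq0$ for every root $\beta$ on which $\psi_g$ is non-trivial. This
applies to all $\alpha_{ij}$ with $j\geq2$. Put $\n=g^{-1}(0,1)$. The restriction of $\psi_g$ to
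the root group of $\alpha_{i1}$ is $x\mapsto e(n_ix)$. At most one $n_i$ vanishes, and for that $i$
the character $\psi_g$ is non-trivial on $\alpha_0+\alpha_{i1}$. Hence either $\eta$ is dominant,
or there is exactly one $i$ with $\langle\alpha_{i1},\eta\rangle<0$, and for this $i$ we have
$\langle\alpha_0+\alpha_{i1},\eta\rangle\geq0$.

The second case cannot occur. Write $\langle\alpha_{ij},\eta\rangle=m_j-m_{j+1}$, so that
$m_1<m_2\geq m_3\geq\cdots$. The Weyl group of the $i$-th arm permutes the $m_j$ and preserves
$\langle\alpha_0,\eta\rangle+m_1$. Sorting the $m_j$ in decreasing order gives a conjugate $\eta'$
with $\langle\alpha_0,\eta'\rangle=\langle\alpha_0+\alpha_{i1},\eta\rangle\geq0$. So $\eta'$ is
dominant, and hence equals $\varpi$. But then all the $m_j$ are equal, a contradiction.

Therefore $\eta=\varpi$, and we may take $w=1$. These double cosets correspond bijectively to the
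points $\n\in\mathbb P^1(\Q)$. In \eqref{cell}, integrate first over
$U_M(\Q)\backslash U_M(\A)$. If some $n_i=0$, the result is zero by cuspidality. Otherwise it is
$\cW(\pi(a_\n)f_s(u\iota(g)))$, with $u\in R'(\A)$. By the product formula,
\[
E_\psi(s,f)=\sum_{\n}\cJ(f,\n;s)\prod_{p\nmid N}\cJ_p(f_p^\circ,\n;s),
\]
where $\n$ runs over the primitive regular vectors up to sign.

This sum stays absolutely convergent when the product is expanded as a Dirichlet series, because
the expansion only partitions the domain of integration. Now multiply by $\cL(s,\pi)$ and apply
Proposition \ref{prop-local}. By Lemma \ref{lem-hom}, $k^{-s}\cJ(f,\n;s)=\cJ(f,k\n;s)$ when
$\gcd(k,N)=1$, so we obtain \eqref{Z-def}.
\end{proof}

\section{\bf Completion of the proofs of the theorems}\label{sec-7}

\begin{lem}\label{lem-weight}
Let $\Phi$ be a smooth even function on $\R^2\setminus\{0\}$, homogeneous of degree $-s$, which
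vanishes near the three lines $n_i=0$. There is an $f$ with
$Z(s,f;\pi)=\frac12\sum_\n H(\n)\Phi(\n)$ for large $\Re s$. For a fixed support, $f$ is linear and
continuous in $\Phi(\cdot,1)$. It is entire in $s$, and grows polynomially in vertical strips.
\end{lem}

\begin{proof}
Let $v\in S$ and $g_x=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, so that $g_x$
belongs to $\n=(-x,1)$. The elements $u\iota(g_x)$ with $u\in R'$ make up $R$, which is an open
cell of $P\backslash G$. Choose $\rho\in C_c^\infty(R'(\Q_v))$ with integral $1$. For any smooth,
compactly supported $F:\Q_v\to\pi_v$, there is a vector supported on this cell with
\[
f_s(u\iota(g_x))=\rho(u)\,\psi_{g_x}(u)\,F(x).
\]
It satisfies $\cJ_v(f,\n;s)=\prod_i|n_i|^{(1-d_i)/2}\,\cW_v(\pi(a_\n)F(x))$.

Let $v=\infty$. Since $\cW_\infty\neq0$, a partition of unity gives an $F_0$ for which this
expression equals $1$ on a prescribed compact subset of $\R\setminus\{0,1\}$. Then
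$F(x)=\Phi(-x,1)F_0(x)$ gives $\cJ_\infty=\Phi$.

Let $v=p$ divide $N$. The newvector of $\pi_{i,p}$ has Whittaker function
$p^{-k(d_i-1)/2}\lambda_i(p^k)$ at $\operatorname{diag}(c,1,\dots,1)$, for $c\in p^k\Z_p^\times$ and
$k\ge0$ \cite{Miy}. Let $F$ be the newvector of $\pi_p$ times $\one_{\Z_p}$. Add the vector built
in the same way from $g_x\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ with
$x\in p\Z_p$, which belongs to $\n=(1,x)$. The sum has $\cJ_p=H_p$ on the primitive regular vectors
of $\Z_p^2$.

The product of these local vectors is the required $f$. Its restriction to $K$ depends on $s$
through the $s$-th power of a function which is smooth and positive on its compact support.
\end{proof}

We use the following known facts.
\begin{enumerate}
\item[(E1)] $E(h,s,f)$ continues meromorphically to $s\in\C$, and is continuous and linear in $f$.
It equals the Eisenstein series formed from the image of $f_s$ under the global intertwining
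operator. See \cite[IV.1]{MW} for $K$-finite vectors and \cite{Lap} for smooth vectors.
\item[(E2)] $\cL(s,\pi)$ continues meromorphically to $\C$ \cite{La}.
\item[(E3)] The Whittaker coefficient of $E(\cdot,s,f)$ at the identity is
$\cW^G(f_s)/\cL(s,\pi)$ \cite{CS}, \cite[Chapter 7]{Sh}.
\end{enumerate}
The Weyl element in (E1) is the product of the longest elements of $G$ and $M$. It reverses each
arm, and it interchanges the two equal arms in type $E_6$ and in type $D_n$ with $n$ odd. So it
carries $(s,\pi)$ to $(2-s,\pi')$.

\begin{proof}[Proof of Theorem \ref{thm-2}]
The continuation follows from Proposition \ref{prop-global}, (E1) and (E2). By (E1) there is a
meromorphic function $c(s)$, independent of $f$ and $h$, with
\[
\cL(s,\pi)E(h,s,f)=c(s)\,\cL(2-s,\pi')E(h,2-s,\cF(s)f).
\]
Take Whittaker coefficients. By (E3) and the normalization of $\cF(s)$, we get $c(s)=1$. Now
integrate both sides against $\psi^{-1}$ over $U(\Q)\backslash U(\A)$.
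\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1}]
Let $\Phi$ be the even function which equals $\varphi(m/n)m^{-s_1}n^{-s_2}(m+n)^{-s_3}$ in the
first quadrant and vanishes in the second. Lemma \ref{lem-weight} gives
\[
L(s_1,s_2,s_3;\varphi)=Z(s_1+s_2+s_3,f;\pi),
\]
with $f$ entire in $(s_1,s_2,s_3)$. Since $Z(s,\cdot\,;\pi)$ is a meromorphic family of continuous
functionals, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-3}]
Apply $\cW^G$ to $f_s^\circ\prod_{\beta\in R}\Gamma_\R(1+z_\beta)$. The result is Jacquet's
integral for $G(\R)$ times $\prod_{\beta>0}\Gamma_\R(1+z_\beta)$, which is invariant under the Weyl
group \cite{Jac}. Hence $\cF(s)$ maps this vector to the corresponding vector for $(2-s,\pi')$. It
also commutes with translation by $h$, so the claim follows from Theorem \ref{thm-2}.
\end{proof}

\section{\bf Proof of Corollary \ref{cor}}\label{sec-8}

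Consider an Eisenstein series induced from a maximal parabolic subgroup, whose cuspidal datum is
not fixed by the non-trivial Weyl element. Let $z$ be its parameter, with unitary axis $\Re z=0$,
and let $\mathcal M(z)$ be the global intertwining operator. The Maass--Selberg relation
\cite[IV.3]{MW} then has no cross terms. For $x=\Re z>0$ and truncation at a large height $Y$, it
reads
\begin{equation}\label{MS}
\|\wedge^YE\|^2=\frac{e^{2xY}\|f\|^2-e^{-2xY}\|\mathcal M(z)f\|^2}{2x}.
\end{equation}
It follows that $E$ and $\mathcal M(z)$, which are holomorphic on the unitary axis, are
holomorphic for $x\geq0$. For bounded $x$ we also get $\|\mathcal M(z)\|\ll1$ and
$\|\wedge^YE\|\ll x^{-1/2}\|f\|$. Under the hypotheses of the corollary we have
$\pi'\not\simeq\pi$, so this applies to our series with $z=s-1$.

\begin{lem}\label{lem-L}
Under the hypotheses of Corollary \ref{cor}, $\cL(s,\pi)$ is holomorphic for $\Re s\geq1$, and
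grows polynomially in vertical strips there.
\end{lem}

\begin{proof}
Group the roots of $R$ by the coefficient $j$ of $\alpha_0$. This gives (see \cite{La,Sh})
\[
\cL(s,\pi)=\prod_{j=1}^{j_0}L\bigl(1+j(s-1),\
\wedge^j\pi_1\times\wedge^j\pi_2\times\wedge^j\pi_3\bigr),
\]
where $j_0=3,4,6$ for $d=3,4,5$, and the exponent in $\wedge^j\pi_i$ is read modulo $d_i$.

We first show that every Euler product attached to a tensor product of exterior powers of the
$\pi_i$, one for each $i$, converges absolutely and is non-zero when the real part of its argument
is at least $2$. Put $m_i=\prod_j\max(1,|t_{ij}(p)|)$, and let $e_a$ be the elementary symmetric
functions of $t_i(p)$. Then $m_i\leq\sum_a|e_a|$, and $|e_a|=|e_{d_i-a}|$ by unitarity. The
Rankin--Selberg theory \cite{JS} gives $\sum_p|e_a|^2p^{-a\sigma}<\infty$ for $\sigma>1$. Hence
$\sum_pm_2^2p^{-\sigma}$ converges for $\sigma>1$, and $\sum_pm_3^2p^{-\sigma}$ for $\sigma>2$.
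Also $m_1\leq p^{1/4}$ \cite{GJ}. By the Cauchy--Schwarz inequality,
$\sum_pm_1m_2m_3p^{-\sigma}$ converges for $\sigma>7/4$. Finally, unitarity and the bound
$|t_{ij}|<p^{1/2}$ of \cite{JS} give $m_1m_2m_3<p^{7/4}$. This proves the claim.

The factors of $\cL$ are entire standard or Rankin--Selberg $L$-functions, apart from those in the
following table. Each of these is the first $L$-function $L(z,r_1)$ in the constant term of the
Eisenstein series indicated.
\[
\begin{array}{c|c|c|c}
\text{factor}&d&\text{group}&\text{Levi subgroup}\\ \hline
\pi_1\times\pi_2\times\pi_3&3,4,5&G&M\\
\tilde\pi_2\times\wedge^2\pi_3&4&D_6&A_2\times A_3\\
\tilde\pi_2\times\wedge^2\pi_3&5&E_7&A_2\times A_4\\
\pi_1\times\wedge^3\pi_3&5&E_6&A_1\times A_4
\end{array}
\]
Relation \eqref{MS} applies in every row. In the second and third, $\pi_2$ is not self-dual. In the
fourth, the parabolic subgroup is not self-associate. On the spherical vector, $\mathcal M(z)$ acts
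by $\prod_jL(jz,r_j)/L(1+jz,r_j)$ times the corresponding quotient of gamma factors. By
temperedness and Stirling's formula, the product itself is holomorphic and polynomially bounded in
strips within $\Re z\geq1$. There, all its factors except $L(z,r_1)$ have arguments with real part
at least $2$, so they are bounded above and below. The lemma follows.
\end{proof}

Fix a vertical strip. Write $\|f\|_k$ for the Sobolev norms on $K$, where $k$ denotes a large
constant depending on the strip. For large $Y$, truncation does not change $E$ on a given compact
set. Apply \eqref{MS} to derivatives of $E$, and use Sobolev's inequality and Lemma \ref{lem-L}.
We find that $Z(s,f;\pi)$ is holomorphic for $\Re s\geq1$, and that there
\begin{equation}\label{bound}
Z(s,f;\pi)\ll|\Re s-1|^{-1/2}(1+|s|)^k\|f\|_k .
\end{equation}
The same holds for $\pi'$, which satisfies the same hypotheses.

Next let $\Re s\leq1$. The operator $\cF(s)$ is a product of normalized operators of rank one, one
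for each $\beta\in R$ \cite{Sh}. On the part of weight $l$ under the relevant group $SO(2)$, the
factor attached to $\beta$ acts by
\[
\pm\,\Gamma_\R(1-z_\beta+|l|)\,/\,\Gamma_\R(1+z_\beta+|l|).
\]
As $\pi_\infty$ is tempered, $\Re z_\beta\leq0$. So these quotients are holomorphic, and bounded
in the strip by a power of $1+|l|+|s|$. By Theorem \ref{thm-2}, $Z(s,f;\pi)$ is entire and
satisfies \eqref{bound} on both sides of the line $\Re s=1$. Averaging over a disc of radius $1$
removes the integrable factor $|\Re s-1|^{-1/2}$. In particular $L(s_1,s_2,s_3;\varphi)$ is entire.

Finally put $\Phi_s(\n)=\int_0^\infty V(r\n)r^{s-1}dr$, extended to an even function, and let
$f(s)$ be the vector given by Lemma \ref{lem-weight}. It is entire in $s$, and its Sobolev norms
decay rapidly in vertical strips. By Mellin inversion, for large $c$,
\[
\sum_{m,n\geq1}H(m,n)\,V\Bigl(\frac mX,\frac nX\Bigr)
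=\frac1{2\pi i}\int_{(c)}Z(s,f(s);\pi)\,X^s\,ds .
\]
Moving the line of integration to $\Re s=-A$ completes the proof.

\end{document}
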